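# W-symmetry and exact structure constants for the symplectic Toda conformal field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute a family of structure constants of the probabilistic Toda conformal field theory associated to $\mathfrak{sp}_{2n}$, for every rank and every subcritical coupling. Two of the three weights are arbitrary, and the result is a product of $\Upsilon$ functions. This is the type $C$ analogue of the Fateev–Litvinov formula, and it covers the case $B_2=C_2$. Along the way we prove the Ward identities of the $W$-algebra for the Toda theory of every simple Lie algebra.

## 1. Introduction

### 1.1. Toda theories and their structure constants

Toda conformal field theories generalize Liouville theory to any simple Lie algebra $\mathfrak g$, with the $W$-algebra of $\mathfrak g$ in place of the Virasoro algebra. They were constructed from Gaussian Free Fields in [CRV]. The first step in solving them is to compute their three-point functions, or structure constants.

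For $\mathfrak{sl}_2$ these are given by the DOZZ formula, proved in [KRV]. For $\mathfrak{sl}_n$, Fateev and Litvinov [FL] predicted a product formula when one weight is semi-degenerate. Cerclé [C2] proved it for $\mathfrak{sl}_3$ using the Ward identities of [CH], and Yao [Y] treated an imaginary counterpart. When $\mathfrak g$ is not simply laced we know of no such formula, even a conjectural one.

In [C1], Cerclé established Ward identities for the *free-field* correlation functions of every $\mathfrak g$. He proposed to extend them to the interacting theories, and to compute structure constants beyond type $A$, starting with $B_2$. We achieve both goals, the second for all the algebras $C_n$.

#### 1.1.1. The probabilistic definition

Let $e_1,\dots,e_r$ be the simple roots, in a Euclidean space $\mathfrak a$. Fix $\mu_i>0$, and $b>0$ with $b^2|e_i|^2<2$ for all $i$. Define $Q$ by $\langle Q,e_i\rangle=\frac b2|e_i|^2+\frac1b$, and set $\Delta_\alpha=\langle\alpha,Q-\frac\alpha2\rangle$.

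Let $\phi$ be the $\mathfrak a$-valued Gaussian field with covariance $2\ln\frac{|w|_+|w'|_+}{|w-w'|}$, where $|w|_+=\max(|w|,1)$. The Toda field is $\Phi=\phi+c-4Q\ln|\cdot|_+$. The constant $c$ is integrated against $e^{-2\langle Q,c\rangle}dc$, where $dc$ is Lebesgue measure in the coordinates $b\langle e_i,c\rangle$. Using circle averages, set
$$V_\alpha(z)=\lim_{\epsilon\to0}\epsilon^{|\alpha|^2}e^{\langle\alpha,\Phi_\epsilon(z)\rangle},\qquad M_i=V_{be_i}(w)\,d^2w,\qquad U=\sum_i\mu_iM_i .$$
Also let $V_\alpha(\infty)=\lim_{z\to\infty}|z|^{4\Delta_\alpha}V_\alpha(z)$.

The correlation function $\langle\prod V_{\alpha_k}(z_k)\rangle$ is the integral of $\prod V_{\alpha_k}(z_k)\,e^{-U(\mathbb C)}$. It is finite and positive under the *Seiberg bounds* [CRV]:
$$\alpha_k\in\mathcal A:=\{\alpha:\langle Q-\alpha,e_i\rangle>0\ \ \forall i\},\qquad \sum_k\alpha_k-2Q=b\sum_is_ie_i\ \text{ with all }s_i>0.$$
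By Girsanov's theorem the structure constant is
$$\langle V_{\alpha_1}(0)V_{\alpha_2}(1)V_{\alpha_3}(\infty)\rangle=\prod_i\Gamma(s_i)\mu_i^{-s_i}\ \mathbb E\Big[\prod_iZ_i^{-s_i}\Big],\tag{1.1}$$
$$Z_i=\int\frac{|w|_+^{2b\langle\alpha_1+\alpha_2+\alpha_3,e_i\rangle}}{|w|^{2b\langle\alpha_1,e_i\rangle}|w-1|^{2b\langle\alpha_2,e_i\rangle}}\,M_i(d^2w)\Big|_{c=0}.$$

### 1.2. Main results

#### 1.2.1. The structure constants

Let $q=b+1/b$ and $l(z)=\Gamma(z)/\Gamma(1-z)$. The special function $\Upsilon=\Upsilon_b$ of the DOZZ formula is entire of finite order. Its zeros are real, the zero at $0$ is simple, and it is positive on $(0,q)$. It satisfies
$$\Upsilon(q/2)=1,\qquad\Upsilon(q-z)=\Upsilon(z),\qquad\Upsilon(z+b)=l(bz)\,b^{1-2bz}\,\Upsilon(z).\tag{1.2}$$
Put $b_i=b|e_i|/\sqrt2$ and $m_i=\pi\mu_i\,l(b_i^2)\,b_i^{2-2b_i^2}$.

For $\mathfrak g=\mathfrak{sp}_{2n}$ take $e_i=\varepsilon_i-\varepsilon_{i+1}$ and $e_n=2\varepsilon_n$, with $(\varepsilon_i)$ orthonormal. The subcritical range is then $0<b<1/\sqrt2$. In the notation of [C1] it is $\gamma=2b\in(0,\sqrt2)$. Set
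$$\alpha_*=\tfrac q2(1,\dots,1),\qquad C(x,y)=\langle V_{Q-x}(0)V_{\alpha_*}(1)V_{Q-y}(\infty)\rangle,$$
$$\Lambda(t)=2^{\,t^2-q^2/16}\,\frac{\Upsilon_{\sqrt2b}(\sqrt2\,t)}{\Upsilon_{\sqrt2b}(\sqrt2\,q/4)},\qquad N(x)=\prod_{i<j}\Upsilon(x_i-x_j)\Upsilon(x_i+x_j)\prod_i\Lambda(x_i).$$

**Theorem 1.1.** *Let $n\ge1$ and $0<b<1/\sqrt2$. Assume the Seiberg bounds, which here read $x_1>\dots>x_n>0$, $y_1>\dots>y_n>0$ and $x_1+y_1<q/2$. Then*
$$C(x,y)=2\big(b\,\Upsilon'(0)\big)^n\prod_{i=1}^nm_i^{-s_i}\ \frac{N(x)\,N(y)}{\prod_{i,j=1}^n\Upsilon\big(\frac q2+x_i+y_j\big)\,\Upsilon\big(\frac q2+x_i-y_j\big)}.\tag{1.3}$$

For $n=1$ this is a case of the DOZZ formula. For $n=2$ it gives structure constants of the $B_2$ theory, at weights different from those suggested in [C1].

#### 1.2.2. Ward identities

Let $F_\alpha$ be the Fock space of polynomials in the derivatives $\partial^k\Phi$, $k\ge1$, graded by the level $|u|$. It is a module over the Heisenberg vertex algebra $F_0$ generated by $J=\partial\Phi$, with $J(w)V_\alpha(0)\sim-\alpha/w$.

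Let $\mathcal W\subset F_0$ be the intersection of the kernels of the screening operators of weights $be_i$. For $a\in\mathcal W$ of weight $s$ write $a(w)=\sum a_jw^{-j-s}$. Let $a[\nu]$ be the eigenvalue of $a_0$ on the top vector of $F_{Q-\nu}$.

**Theorem 1.2.** *Let $\mathfrak g$ be any simple Lie algebra, and let $\alpha_1,\dots,\alpha_N,\alpha_\infty$ satisfy the Seiberg bounds. The correlation function extends to a multilinear function*
$$\Big\langle\prod_kV_{\alpha_k}[u_k](z_k)\,V_{\alpha_\infty}(\infty)\Big\rangle,\qquad u_k\in F_{\alpha_k},$$
*with the following properties.*

1. *The derivative $\partial_{z_k}$ replaces $u_k$ by $L_{-1}u_k$.*
2. *For $a\in\mathcal W$ of weight $s$, inserting $a(w):=V_0[a](w)$ gives a rational function of $w$. Its Laurent expansion at $z_k$ is obtained by replacing $u_k$ with $\sum_j(w-z_k)^{-j-s}a_ju_k$. At infinity it is $a[\alpha_\infty-Q]\,w^{-s}+O(w^{-s-1})$ times the original correlation function.*

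### 1.3. Method and outlook

As in [T, FL, KRV, C2], we derive shift equations from degenerate fields. Two difficulties are specific to type $C$. First, the $W$-currents are not known explicitly, so we never use formulas for them.

Second, the dual degenerate field that we can insert within the Seiberg bounds is the spinor field of the Langlands dual algebra $\mathfrak{so}_{2n+1}$. Its differential equation has order $2^n$ and is not hypergeometric. We do not solve it. We only locate the zeros and poles of one connection coefficient, and periodicity then determines that coefficient.

Section 2 uses the Hilbert space formalism of [GKRV] and the Liouville reflection relation of [BGKRV]. The reduction to a differential system in Section 5, and its local analysis, adapt arguments of Frenkel–Zhu [FZ] and Huang [H].

We do not treat a generic third weight. We also do not treat $\mathfrak{so}_{2n+1}$ for $n\ge3$, where the analogous four-point functions violate the Seiberg bounds.

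## 2. Toda states: a probabilistic perspective

In Sections 2 and 3, $\mathfrak g$ is arbitrary.

### 2.1. States and gluing

The law of $\Phi$ is invariant under $\Phi\mapsto\Phi\circ\psi+Q\ln|\psi'|^2$ for Möbius maps $\psi$, and it has the Markov property in discs [DKRV, CRV].

For $D=B(z,r)$, restrict $\Phi(z+r\xi)+2Q\ln r$ to the unit circle. Let $c_D$ be its mean and $\varphi_D$ the remainder. For a disc around infinity use the chart $\xi\mapsto1/(r\xi)$.

A *state* is a function $\Psi(c,\varphi)$, where $c\in\mathfrak a$ and $\varphi$ is the free field on the circle, with law $\mathbb P$. Write $\Psi(D)=\Psi(c_D,\varphi_D)$. For disjoint discs, $\langle\prod\Psi_k(D_k)\rangle$ is the integral of $\prod\Psi_k(D_k)\,e^{-U(\mathbb C\setminus\cup D_k)}$.

Suppose the discs lie in the unit disc $\mathbb D$. The conditional expectation of $\prod\Psi_k(D_k)\,e^{-U(\mathbb D\setminus\cup D_k)}$, given the boundary values, is a new state. We call it the *gluing* of the $\Psi_k$. By the Markov property, gluing does not change correlation functions.

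Gluing the single disc $B(0,e^{-t})$ defines a semigroup $S_t$. A superscript $0$ refers to the free theory $\mu=0$. Thus $S^0_t$ is the product of two semigroups: that of $c+\sqrt2B_t-2Qt$, and the Ornstein–Uhlenbeck semigroup $e^{-t(\mathbf N+\tilde{\mathbf N})}$. Here $\mathbf N$ and $\tilde{\mathbf N}$ are the holomorphic and antiholomorphic levels. A state has *spin* $m$ if $\mathbf N-\tilde{\mathbf N}=m$ on it. Since $S_t$ commutes with rotations, it preserves spin.

For $u\in F_\alpha$, let $\Psi^0_{\alpha,u}$ be $e^{\langle\alpha,c\rangle}$ times $u$ evaluated at the origin on the harmonic extension of $\varphi$. The free gluing of such states is computed by the Heisenberg vertex algebra [C1, §3].

We use the norms
$$\|\Psi\|_{a,\eta,p}=\Big\|\sup_c\,e^{-\langle a,c\rangle-\eta|c|}\,|\Psi(c,\cdot)|\Big\|_{L^p(\mathbb P)}.$$

**Lemma 2.1.** *Let $a$ range over a bounded set. There is $K$ such that the following holds for small $\eta>0$.*

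1. *If $\Psi$ has spin $m$ and $t\ge t_0(p)$, then*
$$\|S_t\Psi\|_{a,K\eta,p}\le Ce^{-(2\Delta_a+|m|-K\eta)t}\,\|e^{-\langle a,c\rangle-\eta|c|}\Psi\|_{L^2(dc\otimes\mathbb P)}.$$
*For an arbitrary $\Psi$ this holds with $m=0$.*
2. *If $\sum a_k-2Q$ has positive coordinates in the basis $(e_i)$ and $p$ is large, then $|\langle\prod\Psi_k(D_k)\rangle|\le C\prod\|\Psi_k\|_{a_k,\eta,p}$, locally uniformly in the discs.*

*Proof.* Let $\|\cdot\|_a$ be the norm of $L^2(e^{-2\langle a,c\rangle}dc\otimes\mathbb P)$. On states of spin $m$ we have $\mathbf N+\tilde{\mathbf N}\ge|m|$. So $S_t^0$ has norm at most $e^{-(2\Delta_a+|m|)t}$ on them.

The same bound holds for $S_t$. To see this, truncate the angular Fourier series of the field in the definition of $M_i$, and replace the radial integral by a Riemann sum. The approximate masses converge in probability. Hence $S_t$ is a strong limit of products of free steps and of multiplications by rotation-invariant functions with values in $[0,1]$.

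Next, $|S_t\Psi|\le S^0_t|\Psi|$. The Cauchy–Schwarz inequality in $c$ and hypercontractivity in $\varphi$ then give $\|S_{t_0}\Psi\|_{a,0,p}\le C\|\Psi\|_a$ for some $t_0(p)$. To obtain (1), cut $\Psi$ along the orthants of $c$, which preserves spin. Each piece has finite norm $\|\cdot\|_{a'}$ for some $a'=a+O(\eta)$.

For (2), the variable $c_{D_k}-c$ is Gaussian and does not depend on $c$. The law of $\varphi_{D_k}$ is a Cameron–Martin shift of $\mathbb P$. Integrating over $c$ produces negative powers of the masses $M_i$ outside the discs, and these have all negative moments. Hölder's inequality concludes. ∎

### 2.2. Descendant fields

We write $\Psi=o(\alpha)$ if
$$\big\|\Psi/\max_ie^{\theta\langle e_i,c\rangle}\big\|_{\alpha,\eta,p}<\infty$$
for every $p$, every sufficiently small $\theta>0$ and every $\eta>0$. A state is *regular of weight $\alpha$* if it equals $e^{\langle\alpha,c\rangle}g(\varphi)+o(\alpha)$ with $g\in\bigcap_pL^p$. The first term is its *free part*. We need two facts.

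**(O1)** *If $\alpha\in\mathcal A$ and $\Psi=o(\alpha)$ has spin $m$, then $e^{(2\Delta_\alpha+|m|)t}S_t\Psi\to0$ exponentially fast in the norms above.*

Indeed, cut $\Psi$ according to the index $i$ attaining the maximum. Apply Lemma 2.1 with $a=\alpha+\theta e_i$ and $\eta\ll\theta$, and note that $\Delta_{\alpha+\theta e_i}>\Delta_\alpha$.

**(O2)** *The gluing of regular states of weights $\alpha_k$ is regular of weight $\sum\alpha_k$. Its free part is the free gluing of the free parts.*

Indeed, $1-e^{-U}\le\sum_i(\mu_iM_i)^{\theta/b}$, and $M_i$ is $e^{b\langle e_i,c\rangle}$ times an integrable variable. The inequalities of Hölder and Jensen give the claim.

**Proposition 2.2.** *Let $\alpha\in\mathcal A$, and let $\Psi$ be regular of weight $\alpha$ and spin $m\in\mathbb Z$. Let $\Psi^0_{\alpha,u}$ be the component of its free part on which $\mathbf N=m$ and $\tilde{\mathbf N}=0$. Put $\lambda=2\Delta_\alpha+m$.*

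*As the integer $t$ tends to infinity, $e^{\lambda t}S_t\Psi$ converges in all the norms $\|\cdot\|_{\alpha,\eta,p}$, $\eta>0$, to a state $\Psi_{\alpha,u}$ that depends only on $u$, linearly. This state is regular with free part $\Psi^0_{\alpha,u}$, and $S_t\Psi_{\alpha,u}=e^{-\lambda t}\Psi_{\alpha,u}$ for all $t\ge0$.*

*Proof.* By (O1) we may assume that $\Psi$ equals its free part. Then $\Psi_t:=e^{\lambda t}S_t^0\Psi$ converges to $\Psi^0_{\alpha,u}$ in every $L^p(\mathbb P)$, and
$$e^{\lambda t}S_t\Psi=\Psi_t+\sum_{k=0}^{t-1}e^{\lambda(k+1)}S_k\,(S_1-S_1^0)\,\Psi_{t-k-1}.$$
By (O2), the states $(S_1-S_1^0)\Psi_j$ are $o(\alpha)$, uniformly in $j$. By (O1), the $k$-th term is exponentially small in $k$. Dominated convergence gives the limit. Applying the result to $S_\tau\Psi$ gives the eigenvalue equation. ∎

We define the insertion $V_\alpha[u](z)$ to be $r^{-2\Delta_\alpha-|u|}\Psi_{\alpha,u}(B(z,r))$, and likewise at infinity. By the eigenvalue equation, correlation functions do not depend on the small radius $r$. For $u=1$ they are the usual ones, by Girsanov's theorem and monotone convergence.

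### 2.3. Reflection relations

Put $\lambda_i=\sqrt2\,\langle Q-\alpha,e_i\rangle/|e_i|$ and $N_i(\alpha)=m_i^{\lambda_i/2b_i}\,\Upsilon_{b_i}(\lambda_i)$.

Let $S^{(i)}_t$ and $\Psi_\alpha^{(i)}$ be the semigroup and the primary state of the theory with $\mu_j=0$ for $j\ne i$. This theory is a Liouville theory tensored with free fields. Let $\alpha^0$ be a real point with $\lambda_i=0$. We use the following result.

**Theorem A** ([BGKRV]). *For every $\eta>0$, the state $\Psi^{(i)}_\alpha$ extends holomorphically to a neighbourhood of $\alpha^0$, with values in $e^{\langle\alpha^0,c\rangle+\eta|c|}L^2(dc\otimes\mathbb P)$. The quotient $\hat\Psi^{(i)}_\alpha=\Psi_\alpha^{(i)}/N_i(\alpha)$ is even in $\lambda_i$.*

Being even with at most a simple pole, this quotient is holomorphic. It is nonzero at $\alpha^0$, because the DOZZ formula has only a simple zero there.

**Proposition 2.3.** *Correlation functions are real-analytic in the weights under the Seiberg bounds. Suppose instead that one weight $\alpha$ is near a point $\alpha^0\in\partial\mathcal A$ lying on the wall $\lambda_i=0$ and on no other, all other bounds being strict. Then the correlation function divided by $N_i(\alpha)$ extends analytically near $\alpha^0$. The extension is even in $\lambda_i$ and positive at $\alpha^0$.*

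*Proof.* The state $\hat\Psi_\alpha^{(i)}$ is an eigenvector of $S_t^{(i)}$, by analytic continuation. As in Lemma 2.1, its norms $\|\cdot\|_{\alpha^0,K\eta,p}$ are therefore bounded near $\alpha^0$. Set
$$\hat\Psi_\alpha=\hat\Psi^{(i)}_\alpha+\sum_{k\ge0}e^{2\Delta_\alpha(k+1)}S_k\big(S_1-S_1^{(i)}\big)\hat\Psi^{(i)}_\alpha .$$
As in (O2), the difference $S_1-S_1^{(i)}$ gains a factor $\max_{j\ne i}e^{\theta\langle e_j,c\rangle}$. Moreover $\Delta_{\alpha^0+\theta e_j}>\Delta_{\alpha^0}$ for $j\ne i$. So for $\eta\ll\theta\ll1$ the series converges uniformly for complex $\alpha$ near $\alpha^0$.

Its sum is holomorphic and even in $\lambda_i$. For $\alpha\in\mathcal A$ it equals $\Psi_{\alpha,1}/N_i(\alpha)$, by Proposition 2.2. Lemma 2.1(2) transfers these properties to correlation functions. The same series, started from $e^{\langle\alpha,c\rangle}$ and $S^0$, gives analyticity inside $\mathcal A$.

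It remains to prove positivity. The state $\hat\Psi_{\alpha^0}$ is nonnegative. Let $c$ tend to infinity in the direction $\alpha^0-Q$, which is orthogonal to $e_i$. Along this ray $e^{-\langle\alpha^0,c\rangle}\hat\Psi^{(i)}_{\alpha^0}$ is constant, while $e^{-\langle\alpha^0,c\rangle}$ times the series tends to zero. Hence $\hat\Psi_{\alpha^0}\ne0$. It is an eigenvector of the positivity improving semigroup $S_t$, so it is positive almost everywhere. ∎

## 3. From the screening operators to Ward identities

We prove Theorem 1.2. All limits below are locally uniform in the insertion points, by Lemma 2.1(2).

### 3.1. Derivatives

Let $f(z)$ be a correlation function containing $V_\alpha[u](z)$. The averages
$$\frac1{2\pi r}\int_0^{2\pi}e^{-i\vartheta}f(z+re^{i\vartheta})\,d\vartheta$$
converge to $\partial_zf$ in the sense of distributions as $r\to0$.

Glue the averaged insertion into the disc $B(z,2r)$. By (O2) this gives a fixed regular state of spin $|u|+1$. After rescaling, the component of its free part with $\tilde{\mathbf N}=0$ is $L_{-1}u$. By Proposition 2.2 the averages converge to the correlation function with $L_{-1}u$ in place of $u$. This proves (1).

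### 3.2. Holomorphy of the currents

Let $f(w)$ be a correlation function containing $a(w)$. Let $\chi$ be a smooth radial function with values in $[0,1]$, equal to $0$ near the origin and to $1$ on $\{|\xi|\ge\frac12\}$.

Define $f_r(w)$ by inserting the free field $a(w)$ and weighting $U$ by $\chi((\cdot-w)/r)$. By Proposition 2.2, $f_r\to f$ as $r=e^{-t}\to0$.

The field is free inside the hole, and there $a(w)$ is holomorphic. So $\partial_{\bar w}$ acts only on the cutoff:
$$\partial_{\bar w}f_r=r^{-s-1}\sum_i\mu_i\big\langle\Xi_i(B(w,r))\cdots\big\rangle,\qquad\Xi_i=\mathbb E\big[a(0)\,M_i(\bar\partial\chi)\,e^{-U(\chi)}\,\big|\,c,\varphi\big].$$

The state $\Xi_i$ has spin $s-1$, and it is regular of weight $be_i$. Indeed, $\bar\partial\chi$ is supported away from the unit circle. So for small $\epsilon$ the variable $\mathbb E[M_i(|\bar\partial\chi|)^{1+\epsilon}\,|\,\varphi]$ has all moments, and the proof of (O2) applies.

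We have $be_i\in\mathcal A$ and $\Delta_{be_i}=1$. Since $\chi$ is radial, the component of the free part of $\Xi_i$ with $\tilde{\mathbf N}=0$ is a multiple of the $i$-th screening operator applied to $a$. It vanishes because $a\in\mathcal W$.

Proposition 2.2 now gives $e^{(s+1)t}S_t\Xi_i\to0$. Hence $\partial_{\bar w}f=0$.

### 3.3. Laurent expansions

Consider $\frac1{2\pi i}\oint(w-z_k)^{j+s-1}f(w)\,dw$ over the circle $|w-z_k|=r/2$. It does not depend on $r$.

Glue $a(w)$ and $V_{\alpha_k}[u_k](z_k)$ into $B(z_k,r)$, and integrate over $w$. This gives a fixed regular state of spin $|u_k|-j$, with free part $\Psi^0_{\alpha_k,a_ju_k}$. Letting $r\to0$ and applying Proposition 2.2 identifies the Laurent coefficient.

The same argument applies to $\oint w^{j+s-1}f(w)\,dw$ in a disc around infinity, where the glued state has spin $j$. The integral therefore vanishes for $j<0$. For $j=0$ the free part is computed by replacing $J(w)$ with $-(2Q-\alpha_\infty)/w$, which yields the scalar $a[\alpha_\infty-Q]$. This proves (2). ∎

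## 4. Representation theory of the $W$-algebra of type $C$

From now on $\mathfrak g=\mathfrak{sp}_{2n}$. Both sides of (1.3) are continuous in $b$. For the left side this follows from (1.1), since the masses are continuous in probability and their negative moments are locally bounded. We may therefore take $b$ outside a countable set, with $b^2$ irrational.

Then $\mathcal W$ is the $W$-algebra of $C_n$ at coupling $b$, and also that of $B_n$ at coupling $1/b$ [FF, FBZ]. It is freely generated by fields $W^k$ of weights $2k$, $1\le k\le n$. The polynomials $a[\nu]$ are Weyl invariant, and in particular even.

Let $\varpi$ be one of the two vectors
$$b\,\varepsilon_1,\qquad\tfrac1{2b}(1,\dots,1).$$
Let $O$ be its Weyl orbit and $d=|O|$, so that $d=2n$ or $d=2^n$. Let $E\subset F_{-\varpi}$ and $M_*\subset F_{\alpha_*}$ be the $\mathcal W$-submodules generated by the top vectors $v_1$ and $v_*$. Below, $a$ runs over the homogeneous elements of $\mathcal W$ of positive weight $s$.

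**Proposition 4.1.**

1. *The span of the subspaces $a_{-j}E$ with $j\ge s$ has codimension $d$ in $E$.*
2. *The span of the subspaces $a_{-j}M_*$ with $j\ge s-1$ contains every positive level of $M_*$.*

*Proof of (1).* Let $V$ be the vector representation of $C_n$ or the spin representation of $B_n$, so that $\dim V=d$. At irrational level, the Drinfeld–Sokolov reduction of the Weyl module induced from $V$ is irreducible. It embeds in $F_{-\varpi}$ with image $E$ [AF]. Reduction commutes with passing to the associated graded module [A2, §4]. Hence $\operatorname{gr}E$ is free of rank $\dim V$ over $\operatorname{gr}\mathcal W$. ∎

*Proof of (2).* Write
$$\nu_*:=Q-\alpha_*=b\,\sigma+\tfrac1b\,\rho_D,\qquad\sigma=(n-\tfrac12,\dots,\tfrac12),\qquad\rho_D=(n-1,\dots,0).$$

*Step 1: $M_*$ is irreducible.* Let $D_\ell(\nu)$ be the determinant at level $\ell$ of the map from the Verma module to $F_{Q-\nu}$. Up to a nonzero constant it equals
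$$\Pi_\ell(\nu)=\prod_{e>0}\ \prod_{k,k'\ge1}\Big(\langle\nu,e\rangle-\tfrac{kb}2|e|^2-\tfrac{k'}b\Big)^{p_n(\ell-kk')},$$
where $p_n$ counts $n$-tuples of partitions.

We recall the proof of this classical formula. The algebra $\mathcal W$ lies in the product of the Virasoro algebra of $e_i$ with the orthogonal Heisenberg algebra. So the Virasoro formula [TK] shows that $D_\ell/\Pi_\ell$ is invariant under each simple reflection. A pole along $\langle\nu,e\rangle=\kappa>0$ would then give a pole along $\langle\nu,e\rangle=-\kappa$, which is impossible. Each $W^k$ has degree at most $2k$ in $J$, and $\sum(2k-1)$ is the number of positive roots. This gives $\deg D_\ell\le\deg\Pi_\ell$. Finally $D_\ell\not\equiv0$, since generic Verma modules are irreducible.

As $\nu_*$ is dominant, $D_\ell(-\nu_*)\ne0$ for all $\ell$. So the contragredient of $F_{\alpha_*}$ is generated by its top vector. Every nonzero submodule of $F_{\alpha_*}$ therefore contains $v_*$.

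*Step 2: the character.* In the $B_n$ presentation, with $k+h^\vee=-b^2$, the module $M_*$ is the reduction of the irreducible affine module whose $\rho$-shifted finite weight is $\rho_D-(k+h^\vee)\sigma$.

The positive integral roots of this weight are the $e+\langle\sigma,e\rangle\delta$, with $e$ a positive root of $D_n$. The weight is dominant and regular for them, and no finite root is integral. The affine character is thus the alternating sum of Verma characters over the Weyl group of $D_n$ [KT]. The same formula holds after reduction [A1, Theorem 7.7.1]. By the denominator identity,
$$\operatorname{ch}M_*=\frac{\prod_{e\in D_n^+}(1-t^{\langle\sigma,e\rangle})}{\prod_{j\ge1}(1-t^j)^n}=\prod_{k=1}^n\ \prod_{j\ge2k-1}\frac1{1-t^j}.$$
It therefore suffices to prove that the ordered monomials in the modes $W^k_{-j}$ with $j\ge2k-1$, applied to $v_*$, are linearly independent.

*Step 3: the classical limit.* Let $b\to\infty$ with $u=J/b$ fixed. By [FF, DS], the generators can be chosen rational in $b$ and converging to the coefficients $\bar W^k$ defined by
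$$\mathcal L=(\partial-u_1)\cdots(\partial-u_n)\,\partial\,(\partial+u_n)\cdots(\partial+u_1)=\partial^{2n+1}+\sum_k\big(\bar W^k\partial^{2n+1-2k}+\partial^{2n+1-2k}\bar W^k\big).$$
On $F_{\alpha_*}$ we have $u_i=-\frac1{2w}+\tilde u_i$ in the limit, where $\tilde u_i$ is an arbitrary power series. Our monomials converge to products of Laurent coefficients of the $\bar W^k$.

With $\mathsf A=(\partial-\tilde u_1)\cdots(\partial-\tilde u_n)$,
$$w^{1/2}\mathcal Lw^{1/2}=(-1)^n\mathsf A\,(w\partial+\tfrac12)\,\mathsf A^\dagger=\partial^n(w\partial+\tfrac12)\partial^n+\sum_k\big(c_k\partial^{2n+1-2k}+\partial^{2n+1-2k}c_k\big),$$
where the $c_k$ are power series. The relevant Laurent coefficients of the $\bar W^k$ are related to the Taylor coefficients of the $c_k$ by a triangular linear map. So it is enough to show that the differential of $\tilde u\mapsto(c_k)$ at $\tilde u=0$ is onto in each level $j$.

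This differential is $\mathsf{BD}-(\mathsf{BD})^\dagger$, where $\mathsf D=(w\partial+\frac12)\partial^n$ and $\mathsf B$ is an arbitrary operator of order less than $n$ with power series coefficients.

An operator of level $j$ acts by $w^t\mapsto\pi(t)w^{t+j-2n}$. Taking the adjoint changes the sign of $\tau=t+\frac{j+1}2-n$. Let $L=\min(j,2n)$.

- The operators with power series coefficients correspond to the multiples of $\pi_0=\prod_{0\le k<2n-L}(t-k)$. This polynomial has the parity of $L$ in $\tau$.
- The operators $\mathsf{BD}$ correspond to the multiples of $\pi_0\pi_1$ of degree at most $2n$, where $\pi_1=(t-n+\frac12)\prod_{2n-L\le k<n}(t-k)$.

The roots of $\pi_1$ are distinct, they satisfy $\tau>0$, and there are at most $\lfloor L/2\rfloor+1$ of them.

Now let $\pi_0f$ be odd in $\tau$ and of degree less than $2n$. By interpolation there is a polynomial $h$, of degree at most $L$ and with the parity of $L$, such that $\pi_1$ divides $f+h$. Then $\mathsf{BD}=\frac12\pi_0(f+h)$ is mapped to $\pi_0f$. This proves surjectivity, and hence independence for $b$ outside a countable set. ∎

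## 5. From representation theory to differential equations

Consider
$$G(z)=\langle V_{Q-x}(0)\,V_{-\varpi}(z)\,V_{\alpha_*}(1)\,V_{Q-y}(\infty)\rangle .$$
The Seiberg bounds hold when $x,y$ are strictly dominant and $x_1+y_1<\frac q2-\varpi_1$. This region is nonempty for both choices of $\varpi$. Write $[v\otimes u]$ for the same correlation function with $v\in E$ inserted at $z$ and $u\in M_*$ inserted at $1$.

### 5.1. A Fuchsian system

Put $a_z(f)=\operatorname{Res}_{w=z}f(w)\,a(w-z)$. Let $g$ be a rational function with poles only at $z$ and $1$. Theorem 1.2 and the residue theorem give
$$[a_z(w^{s-1}g)v\otimes u]+[v\otimes a_1(w^{s-1}g)u]=\big(g(\infty)a[y]-g(0)a[x]\big)\,[v\otimes u].\tag{5.1}$$

Choose real homogeneous vectors $v_1,\dots,v_d$ spanning a complement of the subspace in Proposition 4.1(1). For $h\in O$ set
$$\lambda_h(x)=\langle Q,\varpi\rangle-\langle x,h\rangle.$$

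**Proposition 5.1.** *The vector $([v_j\otimes v_*])_j$ solves a system $\partial_z\mathbf F=A(z)\mathbf F$. The entries of $A$ are polynomials in $z^{\pm1}$ and $(1-z)^{-1}$, whose coefficients are real Weyl-invariant polynomials in $x$ and in $y$. Moreover:*

1. *After the $j$-th component is multiplied by $z^{|v_j|}$, the system is Fuchsian at $0$ and at $\infty$. The local behaviours are $z^{\lambda_h(x)}$ and $z^{-\lambda_h(y)-2\Delta_{-\varpi}}$, for $h\in O$. The corresponding eigenvectors can be taken polynomial in the weights, with first component $1$.*
2. *After the $j$-th component is multiplied by $(z-1)^{|v_j|}$, the system is Fuchsian at $1$. Its residue there does not depend on $(x,y)$.*

*Proof.* Regard (5.1) as a set of relations on $E\otimes M_*$, and order tensors first by total level, then by level in $M_*$.

If $g$ has a pole of order $k\ge0$ at $1$ and no pole at $z$, then (5.1) expresses $v\otimes a_{-(s-1+k)}u$ through lower tensors. If $g$ has a pole of order $k\ge1$ at $z$ and no pole at $1$, it does the same for $a_{-(s-1+k)}v\otimes v_*$. By Proposition 4.1, every tensor reduces to the $v_j\otimes v_*$. Applying this to $L_{-1}v_j\otimes v_*$ gives the system.

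Let $t=z-1$. Near each singular point, make the following choices.

| point | $g$ reducing $E$ | $g$ reducing $M_*$ | normalization of $v\otimes u$ |
|---|---|---|---|
| $0$ | $\big(\frac z{w-z}\big)^k$ | $\big(\frac w{w-1}\big)^k$ | $z^{\lvert v\rvert}$ |
| $\infty$ | $\big(\frac w{w-z}\big)^k$ | $(w-1)^{-k}$ | $z^{\lvert v\rvert}$ |
| $1$ | $t^{s-1}\big(\frac t{w-z}\big)^k$ | $t^{s-1}\big(\frac t{w-1}\big)^k$ | $t^{\lvert v\rvert+\lvert u\rvert}$ |

In each case all coefficients are regular at the point, and the leading one is a unit. So each reduction yields a system that is Fuchsian there. In the last row $x$ and $y$ enter only with a factor $t^{s-1}$, so the residue does not depend on them.

At $z=0$ the relations reducing $E$ become
$$a_1\big(\xi^{s-1}(\xi-1)^{-k}\big)v+(-1)^ka[x]\,v\equiv0,\qquad k\ge1.\tag{5.2}$$
The residue $A_0(x)$ expresses $(L_{-1}+|v_j|)v_j$ in terms of the $v_k$, modulo (5.2).

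Let $x'$ be a Weyl conjugate of $x$. Consider the matrix element of the free vertex operator of $v\in E$ between the top vectors of $F_{Q-x'}$ and $F_{Q-x'-\varpi}$. As a function of $v$ it satisfies (5.2), and it equals $1$ on $v_1$. It is an eigenvector of $A_0(x)$ with eigenvalue $\lambda_\varpi(x')$. This gives all $d$ eigenvalues $\lambda_h(x)$. The computation at infinity is the same.

It remains to see that the three reductions give the same matrix $A$. Over the field $\mathbb C(x,y,z)$, the quotient of $E\otimes M_*$ by (5.1) carries the connection $\partial_z+L_{-1}$. It is nonzero, because $G\ne0$ on an open set of weights. Modulo $\mathbb Z$, its exponents at $0$ form a nonempty subset of $\{\lambda_h(x)\}$. This subset is Weyl invariant, so it is the whole set. The quotient thus has rank $d$, the $v_j\otimes v_*$ form a basis, and $A$ is unique. ∎

### 5.2. Single-valuedness

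Call $(x,y)\in\mathbb C^{2n}$ *non-resonant* if $\langle x,h-h'\rangle$ and $\langle y,h-h'\rangle$ are not integers for $h\ne h'$. There are then Frobenius bases $\mathbf F_h$ at $0$ and $\tilde{\mathbf F}_h$ at $\infty$. We normalize their first components $F_h$ and $\tilde F_h$ to begin with a power of $-z$. A solution is determined by its first component.

Write $F=\mathsf M\tilde F$ along the negative axis. The matrix $\mathsf M$ is holomorphic on the non-resonant set and real for real weights.

It is also meromorphic of finite order on $\mathbb C^{2n}$. Indeed, the $k$-th step of the Frobenius recursion inverts a matrix of determinant $\prod_{h'}(\lambda_h-\lambda_{h'}+k)$. This inverse is $O(1/k)$ once $k$ exceeds a polynomial in $|(x,y)|$. So $\mathbf F_h/\prod_{h'}\Gamma(1+\lambda_h-\lambda_{h'})$ is entire of finite order for small $z$. Gronwall's lemma extends this along the axis.

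**Lemma 5.2.**

1. *The monodromy is irreducible for generic $(x,y)$.*
2. *For real non-resonant weights within the Seiberg bounds,*
$$([v_j\otimes v_*])_j=\sum_hX_h\,\mathbf F_h\overline{F_h},\qquad G=\sum_hY_h|\tilde F_h|^2,$$
*with $X_\varpi=C(x+\varpi,y)$ and $Y_\varpi=C(x,y+\varpi)$. If the monodromy is irreducible, all the $X_h$ are nonzero.*
3. *The ratio $\varrho=C(x,y+\varpi)/C(x+\varpi,y)$ extends to a meromorphic function of finite order on $\mathbb C^{2n}$. It is holomorphic and nonzero at every non-resonant point with irreducible monodromy.*

*Proof.* (1) An invariant subspace is spanned by the $F_h$ with $h\in S$, and also by the $\tilde F_h$ with $h\in S'$, for some subsets $S,S'\subset O$. For each pair $(S,S')$ this is an analytic condition on $(x,y)$. Suppose it holds identically. Weyl invariance in $x$ shows that it also holds for every Weyl translate of $S$, with the same $S'$. Hence $S$ is Weyl invariant, so it is empty or equal to $O$.

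(2) Locally the vector is $\sum\mathbf F_h\,c_h$ with antiholomorphic $c_h$. Since $G$ is real, the $c_h$ lie in the span of the $\overline{F_{h'}}$. Single-valuedness at $0$ and $\infty$ makes both expansions diagonal.

For $|z|<1$, the function $G$ is $|z|^{2\lambda_\varpi(x)}|1-z|^{2\langle\alpha_*,\varpi\rangle}$ times an expression of the form (1.1). In that expression $Z_i$ has the extra weight $(|w-z|/|w|_+)^{2b\langle\varpi,e_i\rangle}$. Dominated convergence as $z\to0$ gives $X_\varpi$, because $\lambda_\varpi(x)$ is the smallest exponent. The inversion $w\mapsto1/w$ gives $Y_\varpi$.

The diagonal matrices $X$ and $Y$ satisfy
$$\mathsf M^{\mathsf T}X\,\mathsf M=Y.\tag{5.3}$$
For any diagonal solution of (5.3), the matrix $X$ intertwines the two generators of the monodromy with their transposes. In the irreducible case a nonzero solution is therefore invertible, and unique up to a scalar.

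(3) The linear system (5.3) has a nonzero solution on an open set of real weights, hence at every non-resonant point. On the irreducible locus its solutions form a holomorphic line bundle, and $\varrho=Y_\varpi/X_\varpi$ is finite and nonzero there. Cramer's rule shows that $\varrho$ is meromorphic of finite order. ∎

### 5.3. The local monodromy at $1$

Let $T$ be the monodromy around $z=1$. By Proposition 5.1(2), its eigenvalues do not depend on $(x,y)$.

**Lemma 5.3.** *The eigenvalues of $T$ are among the $e^{2\pi i\lambda_h(\nu_*)}$. In particular the exponents at $1$ are real.*

*Suppose that $\varpi=b\varepsilon_1$, and that $(x,y)$ is a generic real point within the Seiberg bounds. Then $T$ is semisimple. Moreover, the first component of an eigenvector for $e^{2\pi i\lambda_h(\nu_*)}$ is $(z-1)^{\lambda_h(\nu_*)}$ times a holomorphic function.*

*Proof.* Take such a generic real point, for either $\varpi$. Allow also a $\mathcal W$-descendant $u_0$ at $0$, and write $[u_0\otimes v\otimes u]$. The test functions $w^{s-1-j}$ with $j\ge1$ reduce these functions to the previous ones.

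Let $t=z-1$. Glue $v$ and $u$ into $B(1,2|t|)$ and apply Lemma 2.1. This gives
$$|t|^{|v|+|u|}\,\big|[u_0\otimes v\otimes u]\big|=O(|t|^{-K}),$$
with $K$ independent of $u_0,v,u$.

These functions have convergent expansions in the terms $t^\lambda\bar t^{\lambda'}\ln^kt\,\ln^{k'}\bar t$. The bound forces $\operatorname{Re}(\lambda+\lambda')\ge-K$ in every term of the normalized functions. Extract the coefficient of one antiholomorphic term. The result is a holomorphic solution of all the Ward identities, whose normalized exponents are bounded below uniformly in $u_0,v,u$. These coefficients span the solution space, because all the $X_h$ are nonzero. So every solution has such a lower bound.

Take a nonzero solution in a generalized eigenspace of $T$, and let $\lambda$ be its lowest normalized exponent. Let $\psi(u_0\otimes v\otimes u)$ be the coefficient of $t^\lambda$, a polynomial in $\ln t$.

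Apply the Ward identities to the test function $t^{s-1}f(\frac{w-1}t)$, where $f(\xi)$ has poles only at $0$ and $1$ and has degree at most $s-2$. The contribution of $w=\infty$ vanishes, and that of $w=0$ is of higher order in $t$. So $\psi$ vanishes on
$$u_0\otimes\big(a_1(f)v\otimes u+v\otimes a_0(f)u\big).$$
Here $a_0(f)$ denotes the residue at $\xi=0$, as in §5.1.

The choices $f=\xi^{s-1-j}$ with $j\ge1$ show that $\psi(u_0\otimes\cdot\otimes v_*)\ne0$ for some $u_0$. The choices $f=\xi^{s-1}(\xi-1)^{-k}$ show that this functional satisfies (5.2) with $x=\nu_*$. Hence $t^\lambda\psi(u_0\otimes v_j\otimes v_*)$ solves the equation $t\partial_t=A_0(\nu_*)$. It follows that $\lambda=\lambda_h(\nu_*)$ for some $h$.

If $\varpi=b\varepsilon_1$, the numbers $\lambda_h(\nu_*)$ are distinct modulo $\mathbb Z$, because $b^2$ is irrational. So $\psi$ contains no logarithm. Applying $T-e^{2\pi i\lambda}$ gives a solution whose exponents all lie in $\lambda+\mathbb Z_{>0}$. By what precedes, that solution is zero. ∎

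### 5.4. The vector field

**Proposition 5.4.** *Let $\varpi=b\varepsilon_1$. For $h\in O$ set*
$$\xi_h=\langle x,\varpi-h\rangle,\qquad\zeta_h=\tfrac{1-b^2}2-\langle x,\varpi\rangle-\langle y,h\rangle.$$
*Then*
$$\frac{C(x,y+b\varepsilon_1)}{C(x+b\varepsilon_1,y)}=\prod_{h\ne\varpi}\frac{l(\zeta_h-\zeta_\varpi)\,l(\xi_h+\zeta_\varpi)}{l(\xi_h)\,l(\zeta_h)}.\tag{5.4}$$

*Proof.* We first find the multiplicities of the eigenvalues of $T$. Note that $\lambda_\varpi(\nu_*)=bq/2$. Put $\kappa=\frac q2-b$.

Let $x_1+y_1$ increase to $\kappa$, so that $s_1\to0$, with $x$ non-resonant in the limit. In the representation of $G$ used above, only $Z_1$ depends on $z$. Hence $s_1G$ converges to a positive multiple of $|z|^{2\lambda_\varpi(x)}|1-z|^{bq}$. Comparing with Lemma 5.2(2) gives
$$F_\varpi=(-z)^{\lambda_\varpi(x)}(1-z)^{bq/2}\qquad\text{when }x_1+y_1=\kappa.$$
By analytic continuation and Weyl invariance, $F_h=(-z)^{\lambda_h(x)}(1-z)^{bq/2}$ whenever $x$ is non-resonant and $\langle x,h\rangle+\langle y,h'\rangle=b\kappa$ for some $h'\in O$.

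Take $x_i=\tau+2\kappa(i-1)$ and $y_i=x_i+\kappa$, with $\tau$ generic. Then $x$ is non-resonant, and the condition holds for every $h\ne\varpi$. So $e^{\pi ibq}$ is an eigenvalue of $T$ of multiplicity at least $2n-1$, for all $(x,y)$.

Now let $(x,y)$ be generic and real. Consider the scalar equation of order $2n$ satisfied by the functions $F_h\,(-z)^{-\lambda_\varpi(x)}(1-z)^{-bq/2}$. Its exponents are $\xi_h$ at $0$ and $\zeta_h$ at $\infty$, and they add up to $n(1-b^2)$.

By Lemma 5.3, the equation has $2n-1$ independent holomorphic solutions at $1$. Their exponents are distinct nonnegative integers. The last exponent at $1$ lies in $\langle\nu_*,\varpi-h\rangle+\mathbb Z_{\ge0}$ for some $h$.

Apparent singularities contribute a nonnegative integer to the Fuchs relation. That relation says that this integer and the exponents at $1$ add up to
$$2n(n-1)+nb^2=\big(0+1+\dots+(2n-2)\big)+(n-1+nb^2).$$
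Since $b^2$ is irrational, this forces $h=-b\varepsilon_n$, for which $\langle\nu_*,\varpi-h\rangle=n-1+nb^2$. All the lower bounds are thus attained. There is no apparent singularity, and the holomorphic solutions at $1$ have exponents $0,\dots,2n-2$.

The coefficients of the monic equation then have at most simple poles at $1$. So it is the hypergeometric equation [BH]
$$\prod_h(z\partial_z-\xi_h)-z\prod_h(z\partial_z+\zeta_h)=0.$$
Barnes' connection formula gives
$$\mathsf M_{\varpi\varpi}=\prod_{h\ne\varpi}\frac{\Gamma(1-\xi_h)\Gamma(\zeta_h-\zeta_\varpi)}{\Gamma(\zeta_h)\Gamma(1-\xi_h-\zeta_\varpi)},\qquad(\mathsf M^{-1})_{\varpi\varpi}=\prod_{h\ne\varpi}\frac{\Gamma(1+\zeta_\varpi-\zeta_h)\Gamma(\xi_h)}{\Gamma(\xi_h+\zeta_\varpi)\Gamma(1-\zeta_h)}.$$
By (5.3), $X_\varpi\mathsf M_{\varpi\varpi}=Y_\varpi(\mathsf M^{-1})_{\varpi\varpi}$. This is (5.4). ∎

### 5.5. The spinor field

By a *real hyperplane* we mean a complex hyperplane of $\mathbb C^{2n}$ defined by a real affine equation.

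**Proposition 5.5.** *Let $\varpi=\frac1{2b}(1,\dots,1)$. The zeros and poles of $\varrho$ lie in the union of countably many real hyperplanes and one proper algebraic subset of $\mathbb C^{2n}$.*

*Proof.* The resonant points lie on real hyperplanes. By Lemma 5.2 it remains to treat non-resonant points with reducible monodromy.

Let an invariant subspace correspond to the subsets $S,S'$. The exterior product of its basis solutions has the form
$$z^{\lambda}(1-z)^{\lambda'}P(z),\qquad\lambda=\sum_{h\in S}\lambda_h(x).$$
Here $\lambda'$ is a sum of eigenvalues of the residue at $1$. The factor $P$ is a decomposable multivector of rational functions, with poles of bounded order at $0$ and $1$ and no other finite pole.

Compare with the behaviour at infinity. The linear form
$$\ell(x,y)=\sum_{h\in S}\langle x,h\rangle+\sum_{h\in S'}\langle y,h\rangle$$
is congruent modulo $\mathbb Z$ to one of finitely many constants. These constants are real by Lemma 5.3. If $\ell\not\equiv0$, the point therefore lies on one of countably many real hyperplanes.

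If $\ell\equiv0$, then $\lambda$ and the order of $P$ at infinity do not depend on $(x,y)$. So $P$ ranges over a fixed finite-dimensional space. The existence of a nonzero decomposable $P$ giving a solution is then a Zariski closed condition on $(x,y)$. This condition implies reducibility, so it defines a proper subset by Lemma 5.2(1). ∎

## 6. From differential equations to structure constants

We prove Theorem 1.1. Let $\mathcal F(x,y)$ be the right side of (1.3), and put $R=C/\mathcal F$. Under the Seiberg bounds $R$ is positive and real-analytic.

### 6.1. Weyl invariance

Let
$$\mathcal D=\{(x,y)\in\mathbb R^{2n}:\ \max_i|x_i|+\max_j|y_j|<q/2\}.$$
Let $\mathcal D^\circ$ be obtained by removing the points that lie on two or more reflecting hyperplanes. The removed set has codimension two.

By (1.2), $\mathcal F/N_i(Q-x)$ is invariant under the $i$-th simple reflection of $x$, and it is positive on the corresponding wall in $\mathcal D^\circ$. The same holds for $y$. By Proposition 2.3, $R$ therefore extends to a positive real-analytic function on $\mathcal D^\circ$. This extension is invariant under all permutations and sign changes of the $x_i$, and under those of the $y_j$.

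### 6.2. Periodicity

The relations (1.2) give
$$\frac{\mathcal F(x+b\varepsilon_1,y)}{\mathcal F(x,y)}=\text{const}\cdot\prod_{h\ne b\varepsilon_1}l(\xi_h)\prod_hl(\zeta_h),$$
where the constant does not depend on $(x,y)$. The function $\mathcal F$ is symmetric in $x$ and $y$, so it satisfies (5.4) as well. Thus $R(x+b\varepsilon_1,y)=R(x,y+b\varepsilon_1)$ on an open set.

For any vector $\gamma$, the set $\mathcal D^\circ\cap(\mathcal D^\circ-\gamma)$ is connected, being convex up to a subset of codimension two. Analytic continuation and Weyl invariance therefore give
$$R(p+\gamma)=R(p)\qquad\text{whenever }p,\ p+\gamma\in\mathcal D^\circ,\tag{6.1}$$
for all $\gamma=b(\pm\varepsilon_i,\pm\varepsilon_j)$.

We can compose two such steps near points whose moving coordinates are $\pm b/2$ and whose other coordinates vanish. These points lie in $\mathcal D$, since $b<q/2$. Hence (6.1) holds for every root $\gamma$ of the lattice
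$$\Gamma=\Big\{bk:\ k\in\mathbb Z^{2n},\ \sum k_i\text{ even}\Big\}.$$

The Voronoi cell of $\Gamma$ is $\{|p_k|+|p_{k'}|\le b\ \text{ for all }k\ne k'\}$. It is contained in $\mathcal D$, and its facets are paired by roots. So $R$ extends to a $\Gamma$-periodic, Weyl-invariant, positive real-analytic function on the complement in $\mathbb R^{2n}$ of a closed set of codimension two. We still denote it by $R$.

### 6.3. The dual shift

Now let $\varpi=\frac1{2b}(1,\dots,1)$, and set
$$\mathcal K(x,y)=\varrho(x,y)\,\frac{\mathcal F(x+\varpi,y)}{\mathcal F(x,y+\varpi)}.$$
This function is meromorphic of finite order on $\mathbb C^{2n}$. The divisor of $\mathcal F$ consists of real hyperplanes, so the conclusion of Proposition 5.5 also holds for $\mathcal K$. Moreover,
$$\mathcal K(x,y)=\frac{R(x,y+\varpi)}{R(x+\varpi,y)}$$
on an open subset of $\mathbb R^{2n}$. By analytic continuation this holds at all real points outside a set of codimension two.

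It follows that $\mathcal K$ is $\Gamma$-periodic, and that no real hyperplane belongs to its divisor. The divisor is thus a $\Gamma$-invariant subset of a proper algebraic set. Since $\Gamma$ is Zariski dense, the divisor is empty.

So $\mathcal K$ is entire, of finite order and without zeros. It is therefore the exponential of a polynomial. Being periodic and positive on $\mathbb R^{2n}$, it is constant.

With $v=(\varpi,-\varpi)$ we obtain $R(p)=\mathcal K\,R(p+v)$. Since $R$ is even, $\mathcal K^2=1$, and so $\mathcal K=1$.

Thus $R$ is invariant under translation by $v$ and by all its sign changes. In each coordinate it therefore has the period $1/b$, as well as the period $2b$ coming from $\Gamma$. As $b^2$ is irrational, $R$ is a constant $R_n$.

### 6.4. The normalization

Let $x_1=y_1$ increase to $q/4$, so that $s_1\to0$. By (1.1), $s_1C$ converges to the structure constant of rank $n-1$, with weights $(x_2,\dots,x_n)$ and $(y_2,\dots,y_n)$. For $n=1$ the limit is $1$.

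In $\mathcal F$ we have $\Lambda(q/4)=\Upsilon(q/2)=1$. By the symmetry $\Upsilon(q-z)=\Upsilon(z)$, the factors of the denominator with exactly one index equal to $1$ cancel the factors $\Upsilon(x_1\pm x_j)\Upsilon(y_1\pm y_j)$ of the numerator.

The remaining factor $\Upsilon(\frac q2+x_1+y_1)$ is asymptotic to $b\Upsilon'(0)s_1$ if $n\ge2$, and to $2b\Upsilon'(0)s_1$ if $n=1$. So $s_1\mathcal F$ converges to the expression (1.3) in rank $n-1$, or to $1$ if $n=1$.

Hence $R_n=R_{n-1}=\dots=R_1=1$. This proves (1.3) for $b$ outside a countable set, and for all $b\in(0,1/\sqrt2)$ by continuity. ∎
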